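# The RO(G)-graded homology of a point for every finite group, up to F-isomorphism

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every finite group $G$ we compute the $RO(G)$-graded homology ring of a point up to F-isomorphism, with constant integral or mod $p$ coefficients and including all degrees of mixed sign. The answer is an explicit ring of polynomials on the elementary abelian subquotients of $G$. The proof uses Chern classes that interpolate between the orientation class and the Euler class of a representation. For every compact Lie group, the positive cone on finitely many representations is a finite module over these classes. In contrast, for $G=(C_p)^3$ with $p\ge5$, the whole ring is not finitely generated even modulo nilpotents.

## 1. Introduction

For a compact Lie group $G$, a commutative ring $k$ and a virtual representation $\alpha$, put
$$H_i^G(S^\alpha;k)=\pi_i^G(S^\alpha\wedge H\underline k)=H_G^{\alpha-i}(\mathrm{pt};\underline k).$$
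These groups form the $RO(G)$-graded homology ring of a point. The part in which $\alpha$ is an actual representation is the *positive cone*.

### Previous results

The whole ring has been computed only for special groups. Stong and Lewis treated $C_p$, and Zeng treated $C_{p^2}$. Georgakopoulos [Ge] computed it for $C_4$. He found that it is generated under multiplication, division, restriction and transfer by Euler classes, orientation classes and one further class $s$. After work of many authors (see [DH]), Zhang [Z] recently completed the computation for all cyclic groups. A few noncyclic cases are also known, such as $C_p\times C_p$ with mod $p$ coefficients [GK]. For elementary abelian groups of any rank, the mod $p$ positive cone is known [HK1, HK2, HS].

For general finite groups, the best results come from tensor triangular geometry.

- Balmer and Gallauer [BG] described the Balmer spectrum of permutation modules in terms of elementary abelian subquotients.
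- Miller [M] conjectured that the mod $p$ positive cone of a $p$-group is Noetherian, and proved this for Dedekind groups and $D_8$.
- Gómez and Miller [GM] studied the subring graded by nonnegative multiples of the doubled regular representation. They proved that it is finitely generated and that its Proj is the Balmer spectrum.

These results concern the positive cone and its homogeneous primes. Our main theorem describes the ring itself, in all degrees.

### Results

Fix any finite list $V_1,\dots,V_r$ of complex representations of $G$. For $\mathbf m\in\mathbb Z^r$ write $\alpha=\mathbf mV=\sum m_jV_j$, and set
$$\mathcal R(G;k)=\bigoplus_{\mathbf m\in\mathbb Z^r,\ i\in\mathbb Z}H_i^G(S^{\mathbf mV};k).$$
Let $\mathcal R^+$ be the subring with $\mathbf m\in\mathbb N^r$, and $\mathcal R^{\rm ev}$ the commutative subring with $i$ even. Dimensions of representations are complex dimensions.

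For $G$ finite, one may take the list of complexified nontrivial irreducible real representations. Then $\mathcal R^{\rm ev}$ is the part of the $RO(G)$-graded ring in degrees $2RO(G)$, so it contains the square of every homogeneous class. Remark 7.1 treats the other degrees.

The *perfection* $R_{\rm perf}$ of a commutative $\mathbb F_p$-algebra is its colimit along Frobenius. A homomorphism is an *F-isomorphism* if it induces an isomorphism of perfections. Equivalently, its kernel consists of nilpotents, and its image contains a $p^N$-th power of each element of the target.

Regard an elementary abelian $p$-group $E$ as an $\mathbb F_p$-vector space, and let $S(E)=\operatorname{Sym}(E^*)$. Thus $S(E)_{\rm perf}$ consists of polynomials on $E$ with exponents in $\mathbb N[1/p]$. We identify $\chi\in E^*$ with the character $g\mapsto\zeta^{\chi(g)}$, where $\zeta=e^{2\pi\sqrt{-1}/p}$. A *section* of $G$ is a pair $(H,K)$ in which $H\le G$ is a $p$-group, $K\trianglelefteq H$, and $H/K$ is elementary abelian, possibly trivial.

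**Definition.** The ring $\mathcal Q_p(G)$ is graded by $(\mathbf m,i)\in\mathbb Z[1/p]^{r+1}$. Put $\alpha=\mathbf mV$. An element of degree $(\mathbf m,i)$ is a family
$$f_{H,K}\in S(H/K)_{\rm perf},\qquad f_{H,K}\text{ homogeneous of degree }\dim\alpha^K-i,$$
indexed by the sections of $G$ and satisfying three conditions.

- **(Q1)** The family is invariant under conjugation by $G$.
- **(Q2)** If $K\le H'\le H$, then $f_{H',K}$ is the restriction of $f_{H,K}$.
- **(Q3)** Let $g\in H/K$ generate a subgroup $L/K$ of order $p$. Then
$$f_{H,K}(x+tg)=\varepsilon\, f_{H,L}(\bar x)\,t^{\dim\alpha^K-\dim\alpha^L}+(\text{lower powers of }t).$$
Here $\bar x$ is the image of $x$ in $H/L$, and $\varepsilon=\prod_{c\in\mathbb F_p^\times}c^{\mu_c}$, where $\mu_c$ is the virtual multiplicity of the eigenvalue $\zeta^c$ of $g$ on $\alpha^K$.

If the exponent in (Q3) is negative, both polynomials must vanish. Families are multiplied componentwise.

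**Theorem A.** *For every finite group $G$ and every prime $p$, there are natural isomorphisms of graded rings*
$$\big(\mathcal R^{\rm ev}(G;\mathbb Z)/p\big)_{\rm perf}\ \cong\ \mathcal R^{\rm ev}(G;\mathbb F_p)_{\rm perf}\ \cong\ \mathcal Q_p(G).$$
*The group $H_{2i}^G(S^{\mathbf mV})$ maps to degree $(\mathbf m,i)$.*

After inverting $|G|$, the integral ring is a Laurent ring on orientation classes, so only the primes dividing $|G|$ matter. Inverting instead the orientation class of the regular representation yields group cohomology, and Theorem A then becomes Quillen's theorem [Q]. In particular, an exact answer for all $G$ would include the cohomology of every finite group.

The main input is a finiteness theorem valid for all compact Lie groups.

**Theorem B.** *Let $G$ be a compact Lie group and $k$ a Noetherian commutative ring.*

*(a) An $n$-dimensional complex representation $V$ has natural classes*
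$$c_l(V)\in H^G_{2(n-l)}(S^V;k),\qquad 0\le l\le n,$$
*lifting its Chern classes in $H^{2l}(BG;k)$. The class $c_0$ is the orientation class $u_V$, and $c_n$ is the Euler class $a_V$.*

*(b) The ring $\mathcal R^+(G;k)$ is a finite module over the polynomial ring $P$ on the classes $c_l(V_j)$. More generally, the positive cone on any finite list of real representations is a finitely generated Noetherian $k$-algebra.*

*(c) Let $\mathcal F$ be the graded coherent sheaf on $\mathbb P=\prod_j\mathbb P_k^{\dim V_j}$ defined by the $P$-module $\mathcal R^+$. For every $\mathbf m\in\mathbb Z^r$ there is a convergent spectral sequence*
$$E_2^{s,t}=H^s(\mathbb P,\mathcal F(\mathbf m))_t\ \Longrightarrow\ H^G_{t-s}(S^{\mathbf mV};k).$$

Part (b) contains the statement conjectured in [M], and for finite groups it overlaps with [GM]. Part (c) is a general form of generation by division: classes of every degree are represented by Čech cocycles whose denominators are monomials in Chern classes. This includes the nilpotent classes, which Theorem A does not determine.

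For example, take $G=C_4$ and its faithful character $\lambda$. Then $\mathcal R^+=\mathbb Z[u_\lambda,a_\lambda]/(4a_\lambda)$. Georgakopoulos's extra generator $s\in H_{-3}(S^{-2\lambda})=\mathbb Z/4$ is, up to sign, the Čech class of $1/(u_\lambda a_\lambda)$.

**Theorem C.** *Let $E$ be an elementary abelian $p$-group. In degree $(\mathbf m,i)$, the ring $\mathcal Q_p(E)$ consists of the forms in $S(E)_{\rm perf}$ of degree $\dim\alpha-i$ that have multiplicity at least $\dim\alpha^C-i$ at each $\mathbb F_p$-point $C$ of the projective space of lines in $E$.*

*If $E=(C_p)^3$ and $p\ge5$, then the $RO(E)$-graded integral homology ring of a point is not finitely generated modulo nilpotents.*

The proof of Theorem B combines Venkov's use of unitary groups with Beilinson's exceptional collection on projective space. Schwede [S2] constructed related Chern classes in equivariant bordism. The use of sections in Theorem A is inspired by [BG], but the proof does not use the theorems of [BG], [GM] or [Q].

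## 2. Conventions

We work in the symmetric monoidal $\infty$-category of genuine $G$-spectra. The spectrum $\mathbf H=\mathbf H_G=H\underline k$ is a commutative algebra, and $\mathbf H_G^*(X)=H^*(X/G;k)$ for a $G$-CW complex $X$. We write $\otimes$ for the tensor product of $\mathbf H$-modules.

The spectra $\mathbf H_G$ underlie a global commutative ring spectrum [S1, Chapter 5]. A homomorphism $\varphi:G\to U$ therefore gives a colimit-preserving symmetric monoidal functor $\varphi^*$ from $\mathbf H_U$-modules to $\mathbf H_G$-modules. It takes $S^V\wedge\mathbf H_U$ to $S^{\varphi^*V}\wedge\mathbf H_G$, and it has a right adjoint $\varphi_*$.

For an $\mathbf H$-module $M$, put
$$M\langle\mathbf m\rangle=(S^{\mathbf mV}\wedge M)^G,\qquad \pi_\star M=\bigoplus_{\mathbf m\in\mathbb Z^r}\pi_*M\langle\mathbf m\rangle,\qquad \Gamma M=\bigoplus_{\mathbf m\in\mathbb N^r}\pi_*M\langle\mathbf m\rangle.$$
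Each $M\langle\mathbf m\rangle$ is an object of the derived category of $k$. For complex $V$, the twist of $S^V\wedge S^V$ is equivariantly homotopic to the identity. Hence $\pi_\star$ of a commutative algebra is a ring, graded-commutative with respect to the integer degree [D].

We say that $M$ has *finite type* if $\bigoplus_i\pi_iM\langle\mathbf m\rangle$ is a finitely generated $k$-module for each $\mathbf m\in\mathbb N^r$. If $k$ is Noetherian and $X$ is a finite $G$-spectrum, then $X\wedge\mathbf H$ has finite type. Indeed, the dual of $S^{\mathbf mV}\wedge X$ lies in the thick subcategory generated by orbits, and each orbit has cohomology $k$.

Write $A^X=F(X_+,A)$ for a $G$-space $X$. The map $\mathbf H\to\mathbf H^{EG}$ and the Thom isomorphism give the multiplicative *Borel map*
$$b:H_i^G(S^\alpha;k)\to H^{2\dim\alpha-i}(BG;k).$$

## 3. Chern classes

Let $U=U(n_1)\times\dots\times U(n_r)$, with the list of standard representations $\nu_1,\dots,\nu_r$.

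**Lemma 3.1.** *If $-n_j\le m_j\le-1$ for some $j$, then $\mathbf H_U\langle\mathbf m\rangle=0$.*

*Proof.* Write $U=U(n_j)\times U''$ and $l=-m_j$. We must show that $S^{l\nu_j}\wedge Y$ has zero $\mathbf H_U$-cohomology, where $Y$ is inflated from a finite $U''$-spectrum. By a thick subcategory argument we may take $Y=(U''/J)_+$. The cohomology is then $\widetilde H^*(S^{l\nu_j}/U(n_j);k)$.

Since $l\le n_j$, the Gram matrix identifies $S(l\nu_j)/U(n_j)$ with the set of positive semidefinite Hermitian $l\times l$ matrices of trace one. This set is nonempty and convex. Its unreduced suspension $S^{l\nu_j}/U(n_j)$ is therefore contractible. ∎

Suppose $n_j>0$. Then $S(\nu_j)=U/U'$, where $U'$ is obtained by lowering $n_j$ by one. Dualizing the cofibre sequence $S(\nu_j)_+\to S^0\to S^{\nu_j}$ gives a long exact sequence
$$H_i^U(S^{\mathbf m\nu-\nu_j})\xrightarrow{a_{\nu_j}}H_i^U(S^{\mathbf m\nu})\xrightarrow{\rm res}H^{U'}_{i-2m_j}(S^{\mathbf m\nu'})\to H_{i-1}^U(S^{\mathbf m\nu-\nu_j}).\tag{1}$$

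For $U=U(n)$ and $m=1$, restriction in (1) is an isomorphism when $i\ge2$. We can thus define $c_l\in H^{U(n)}_{2(n-l)}(S^\nu)$ recursively. For $n=0$, put $c_0=1$. For $n>0$, put $c_n=a_\nu$, and for $l<n$ let $c_l$ be the unique lift of the class $c_l$ for $U(n-1)$.

The class $b(c_l)$ is the usual Chern class. This is clear for $l=n$, and follows by induction for $l<n$ because $H^{2l}(BU(n))\cong H^{2l}(BU(n-1))$. Pulling back along $G\to U(n)$ defines $c_l(V)$ and proves Theorem B(a).

**Proposition 3.2.** *The ring $\mathcal R^+(U;k)$ is the polynomial ring $P=k[c_l(\nu_j):1\le j\le r,\ 0\le l\le n_j]$.*

*Proof.* Induct on $\sum n_j$. The case in which all $n_j=0$ is clear. Otherwise choose $j$ with $n_j>0$. By induction, restriction $\mathcal R^+(U)\to\mathcal R^+(U')$ hits a set of generators, so it is onto. Sequence (1), together with Lemma 3.1 when $m_j=0$, gives an exact sequence
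$$0\to\mathcal R^+(U)\xrightarrow{c_{n_j}(\nu_j)}\mathcal R^+(U)\to\mathcal R^+(U')\to0.$$
The polynomial rings fit into the same exact sequence. The claim follows by induction on $m_j$ and the five lemma. ∎

View $c_l(V)$ as a map $\Sigma^{2(n-l)}\mathbf H\to S^V\wedge\mathbf H$.

**Lemma 3.3.** *For every $G$ and every $n$-dimensional $V$, we have $\bigotimes_{l=0}^n\operatorname{cofib}c_l(V)=0$.*

*Proof.* By pullback it suffices to treat $U(n)$. For $n=0$ the object is the cofibre of the identity. For $n>0$, the cofibre of $c_n$ is $\Sigma\,(U(n)/U(n-1))_+\wedge\mathbf H$. By the projection formula, the tensor product is induced from a suspension of the corresponding object for $U(n-1)$, which is zero. ∎

## 4. Finite generation and the spectral sequence

In this section $k$ is Noetherian and $n_j=\dim V_j$.

**Theorem 4.1.** *If $M$ is an $\mathbf H_G$-module of finite type, then $\Gamma M$ is a finitely generated $P$-module.*

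*Proof.* The list defines a homomorphism $\varphi:G\to U$. By adjunction, $\Gamma(\varphi_*M)\cong\Gamma M$ as $P$-modules. So we may assume $G=U$.

Put $\mathcal L^{\mathbf m}=S^{\mathbf m\nu}\wedge\mathbf H$, so that $M\langle\mathbf m\rangle=\operatorname{map}(\mathcal L^{-\mathbf m},M)$. Consider the box $\Box=\prod_j\{0,\dots,n_j\}$. For $\mathbf m\in\Box$ and a complex $C$ of $k$-modules, Lemma 3.1 and Proposition 3.2 give
$$\Gamma(\mathcal L^{-\mathbf m}\otimes_kC)=P(-\mathbf m)\otimes_k\pi_*C.\tag{2}$$
Here $P(-\mathbf m)$ is free on one generator in multidegree $\mathbf m$, and we have used that $P$ is free over $k$.

List the elements of $\Box$ as $\mathbf m^1,\dots,\mathbf m^N$, in order of nondecreasing coordinate sum. Put $M_0=M$, and define $M_s$ as the cofibre of the evaluation map:
$$\mathcal L^{-\mathbf m^s}\otimes_kM_{s-1}\langle\mathbf m^s\rangle\longrightarrow M_{s-1}\longrightarrow M_s.\tag{3}$$
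By (2), every $M_s$ has finite type, and $M_s\langle\mathbf m^s\rangle=0$. If $t<s$, then $\mathbf m^t-\mathbf m^s$ has a negative coordinate, so (2) also gives $M_s\langle\mathbf m^t\rangle\simeq M_{s-1}\langle\mathbf m^t\rangle$. Hence $M_N\langle\mathbf m\rangle=0$ for all $\mathbf m\in\Box$.

Let $e_j$ be the $j$-th basis vector of $\mathbb Z^r$. The zero object of Lemma 3.3 for $\nu_j$ has a finite filtration whose layers are sums of suspensions of $\mathcal L^{qe_j}$, for $0\le q\le n_j+1$. The values $q=0$ and $q=n_j+1$ each occur exactly once. Consequently, if $M_N\langle\mathbf m+qe_j\rangle$ vanishes for $n_j+1$ consecutive values of $q$, it vanishes for all $q$. Applying this in one coordinate at a time gives $\Gamma M_N=0$.

The modules (2) that occur in (3) are finitely generated, and $P$ is Noetherian. Descending induction on $s$, using the long exact sequences of (3), shows that each $\Gamma M_s$ is finitely generated. ∎

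Taking $M=\mathbf H$ proves the first claim of Theorem B(b). For real representations $W_1,\dots,W_r$, take $V_j=W_j\otimes\mathbb C\cong2W_j$ and
$$M=\bigoplus_{\epsilon\in\{0,1\}^r}S^{\sum\epsilon_jW_j}\wedge\mathbf H.$$
Then $\Gamma M$ is the positive cone on the $W_j$. This proves the second claim.

We next use the Čech construction familiar from the work of Greenlees and May. For a monomial $c$ in the Chern classes, the telescope $\mathbf H[c^{-1}]$ is the smashing localization away from $\operatorname{cofib}c$. In particular it is a commutative algebra. Let $F(c)$ be the fibre of $\mathbf H\to\mathbf H[c^{-1}]$.

Let $\mathcal W$ be the finite set of monomials $\prod_{j=1}^rc_{l_j}(V_j)$ in $P$. For $T\subseteq\mathcal W$, let $w_T$ be the product of the elements of $T$.

**Proposition 4.2.** *For every $\mathbf H$-module $M$,*
$$M\simeq\lim_{\emptyset\ne T\subseteq\mathcal W}M[w_T^{-1}],\qquad\text{and}\qquad\pi_\star\big(M[w_T^{-1}]\big)=(\Gamma M)[w_T^{-1}]\quad(T\neq\emptyset).$$

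*Proof.* The module $F(c)$ is built by extensions and colimits from representation suspensions of $\operatorname{cofib}c$. Lemma 3.3 therefore gives $\bigotimes_lF(c_l(V_j))=0$ for each $j$. So a module $M'$ with $M'[c_l(V_j)^{-1}]=0$ for all $l$ is zero. Iterating over $j$, a module with $M'[w^{-1}]=0$ for all $w\in\mathcal W$ is zero.

This applies to $M'=M\otimes\bigotimes_{w\in\mathcal W}F(w)$, which is the total fibre of the cube $T\mapsto M[w_T^{-1}]$. That proves the first claim. The second holds because every $w\in\mathcal W$ has multidegree $(1,\dots,1)$. ∎

This finite limit has a spectral sequence of $P$-modules, with finitely many columns, converging to $\pi_\star M$. Its $E_1$-page is the Čech complex of $\Gamma M$ for the standard affine cover $\{w\ne0\}_{w\in\mathcal W}$ of $\mathbb P$. Taking $M=\mathbf H$ proves Theorem B(c).

The following uniform bound is the key to Theorem A.

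**Corollary 4.3.** *Let $M$ have finite type, and let $c=c_l(V_j)$ satisfy $M[c^{-1}]=0$. Then a single power of $c$ annihilates all of $\pi_\star M$.*

*Proof.* Each element of $\Gamma M$ is killed by some power of $c$. By Theorem 4.1, one power $c^N$ kills all of $\Gamma M$, and hence the $E_1$-page. The filtration of $\pi_\star M$ has at most $|\mathcal W|$ steps, so $c^{N|\mathcal W|}$ kills $\pi_\star M$. ∎

## 5. Perfection and the comparison map

In Sections 5–7 the group $G$ is finite, and $k=\mathbb F_p$ unless stated otherwise. For a commutative $\mathbf H$-algebra $A$ and a subgroup $J\le G$, put
$$\Pi^J(A)=\Big(\bigoplus_{\mathbf m,i}\pi^J_{2i}(S^{\mathbf mV}\wedge A)\Big)_{\rm perf},\qquad \Pi(J)=\Pi^J(\mathbf H).$$
For a subquotient $H/K$ we always use the list $V_1^K,\dots,V_r^K$.

**Lemma 5.1.** *(a) The functor $\Pi^G$ takes finite limits of commutative $\mathbf H$-algebras to limits of rings.*

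*(b) Let $X$ be a finite $G$-complex with $X^G=\emptyset$ and with $X^J$ nonempty and connected for every $J<G$. Then $\Pi^G(A^X)=\lim_{J<G}\Pi^J(A)$, where the limit is over the orbits $G/J$ with $J$ proper.*

*Proof.* (a) The terminal object is preserved, so it suffices to treat a pullback $A=A_1\times_{A_0}A_2$. By the Mayer–Vietoris sequence, the map
$$\pi_\star A\to\pi_\star A_1\times_{\pi_\star A_0}\pi_\star A_2$$
is onto, and its kernel is the image of the boundary map from $\pi_\star A_0$. The boundary map is $\pi_\star A$-linear, and the kernel acts as zero on $\pi_\star A_0$. Hence the kernel has square zero. Perfection kills nilpotents and commutes with finite limits of rings.

(b) For any finite $G$-complex $X$, restriction to orbits maps $\Pi^G(A^X)$ to the ring of natural transformations $\pi_0(X^J)\to\Pi^J(A)$ of functors on the orbit category. This is an isomorphism when $X$ is empty or an orbit. Both sides take homotopy pushouts to pullbacks, so it is an isomorphism for every finite $X$. ∎

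Part (b) is a form of Quillen's argument in [Q].

We next recall the Brauer quotient, called modular fixed points in [BG]. Let $H$ be a $p$-group and $K\trianglelefteq H$. All proper transfers in $\underline{\mathbb F}_p$ vanish. So $\underline{\mathbb F}_p$ has a quotient Green functor whose value at $J$ is $\mathbb F_p$ if $J\supseteq K$ and zero otherwise. Passing to Eilenberg–Mac Lane spectra gives a fibre sequence
$$I_K\to\mathbf H_H\to A_K,\tag{4}$$
whose second map is a map of commutative algebras.

The spectrum $A_K$ restricts to zero on every subgroup not containing $K$. On such spectra, categorical and geometric $K$-fixed points agree [LMS, II.9], and the $K$-fixed points of $A_K$ are $\mathbf H_{H/K}$. Therefore, multiplicatively,
$$\pi_*^J(S^\alpha\wedge A_K)=\begin{cases}H_*^{J/K}(S^{\alpha^K})&\text{if }J\supseteq K,\\0&\text{otherwise.}\end{cases}\tag{5}$$
Thus (4) induces a ring map $\Psi^K:\mathcal R(H)\to\mathcal R(H/K)$. These maps commute with conjugation and with restriction to subgroups containing $K$. They are transitive in $K$, and $\Psi^K(a_V)=a_{V^K}$.

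For elementary abelian $E$, the Euler classes $e_\chi\in H^2(E;\mathbb F_p)$ of characters define an F-isomorphism $S(E)\to H^{2*}(E;\mathbb F_p)$. We use it to identify the perfections of these rings. For $z\in\Pi(G)$, define
$$\theta(z)_{H,K}=b\,\Psi^K\operatorname{res}^G_H(z)\in S(H/K)_{\rm perf}.$$
The map $\theta$ is a ring homomorphism. The family $\theta(z)$ has the required degrees, and it satisfies (Q1) and (Q2) by naturality. We verify (Q3) in the next section.

## 6. Elementary abelian groups

Let $E$ be elementary abelian. For the standard character $\lambda$ of $C_p$, the classical computation says that $H_*^{C_p}(S^\lambda)$ has a basis $u,\kappa,a$ in degrees $2,1,0$. Their Borel images generate $H^0,H^1,H^2$. Pulling back along $\chi:E\to C_p$ gives classes $u_\chi,\kappa_\chi,a_\chi$. We normalize $\kappa$ so that their Borel images are $1,t_\chi,e_\chi$, where $t_\chi\in H^1(E)$ is the class of $\chi$.

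The next lemma is essentially due to Holler and Kriz [HK1, HK2]; see also [HS, BG].

**Lemma 6.1.** *Let $V=\chi_1+\dots+\chi_n$. Then $H_*^E(S^V)$ is spanned by the monomials $z_1\cdots z_n$ with $z_l\in\{u_{\chi_l},\kappa_{\chi_l},a_{\chi_l}\}$, and $b$ is injective on it.*

*Proof.* Induct on $n$, for all $E$ at once. The case $n=0$ is clear. Write $V=V'+\chi$. If $\chi$ is trivial, multiplication by $u_\chi$ is an isomorphism. Otherwise let $E'=\ker\chi$, and consider the exact sequence
$$H_*^E(S^{V'})\xrightarrow{a_\chi}H_*^E(S^V)\longrightarrow T=\pi_*^E(S^V\wedge\mathbf H^{S(\chi)}).$$
By induction, there are monomials $y_1,\dots,y_d\in H_*^E(S^{V'})$ that restrict to a basis of $H_*^{E'}(S^{V'})$. Their Borel images in $H^*(E')$ are linearly independent. The circle $S(\chi)$ has two equivariant cells, both of type $E/E'$, so $\dim T\le2d$.

Since $e_\chi$ is not a zero divisor, the Borel version of $T$ is
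$$H^*(E)/(e_\chi)\cong H^*(E')\otimes\mathbb F_p[t_\chi]/(t_\chi^2).$$
The $2d$ classes $u_\chi y_l$ and $\kappa_\chi y_l$ have independent images there. So their images form a basis of $T$, and the Borel map is injective on $T$. The spanning claim now follows from the exact sequence.

If $z\in H_*^E(S^V)$ has $b(z)=0$, then $z$ maps to zero in $T$, so $z=a_\chi z'$. Then $e_\chi b(z')=0$, and $z'=0$ by induction. ∎

For $f\in S(E)$ and $0\ne g\in E$, let $\deg_gf$ be the degree in $t$ of $f(x+tg)$, with $\deg_g0=-\infty$. This degree is additive on products. For $\alpha=\sum m_\chi\chi$, put
$$\delta_g(\alpha)=\dim\alpha-\dim\alpha^{\langle g\rangle}=\sum_{\chi(g)\ne0}m_\chi,$$
$$Z_\alpha=\{f\in S(E):\deg_gf\le\delta_g(\alpha)\text{ for all }g\ne0\}.$$
The following lemma is a version in characteristic $p$ of a standard fact about power ideals [AP].

**Lemma 6.2.** *If $V=\chi_1+\dots+\chi_n$, then $Z_V$ is spanned by the products $\prod_{l\in I}\chi_l$ with $I\subseteq\{1,\dots,n\}$.*

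*Proof.* These products lie in $Z_V$. For the converse, induct on $n$, for all $E$ at once. If $n=0$, an element of $Z_V$ has degree at most zero in every coordinate, so it is constant.

Write $V=V'+\chi$, where we may assume $\chi\ne0$, and let $f\in Z_V$. The restriction of $f$ to $\ker\chi$ satisfies the bounds for $V'$. By induction, after subtracting a combination of products we may assume that this restriction is zero. Then $f=\chi f'$. Additivity of $\deg_g$ gives $f'\in Z_{V'}$, and induction applies again. ∎

**Proposition 6.3.** *For every finite $G$, the map $\theta$ takes values in $\mathcal Q_p(G)$. For $G=E$ it is an isomorphism.*

*Proof.* We first treat $E$. Every representation is a sum of characters, and trivial summands only shift the integer degree. So we may take the list to consist of all nontrivial characters.

Form the domain
$$Z=\bigoplus_\alpha Z_\alpha u^\alpha\subseteq S(E)[u_\chi^{\pm1}],\qquad u^\alpha=\prod_\chi u_\chi^{m_\chi},$$
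and let $Z^+$ be its positive cone. By Lemmas 6.1 and 6.2, the Borel map identifies the subring of $\mathcal R^+(E)$ generated by the $u_\chi$ and $a_\chi$ with $Z^+$. Under this identification $a_\chi=\chi u_\chi$. Moreover, $\kappa_\chi^2=0$ for odd $p$, and $\kappa_\chi^2=a_\chi u_\chi$ for $p=2$. Hence the even part of $\mathcal R^+(E)$ has perfection $Z^+_{\rm perf}$.

Each $w\in\mathcal W$ contains one factor, $u_\chi$ or $a_\chi$, for each $\chi$. We have $Z^+[w^{-1}]=Z[w^{-1}]$. Proposition 4.2 and Lemma 5.1(a) therefore give
$$\Pi(E)=\Big(\bigcap_{w\in\mathcal W}Z[w^{-1}]\Big)_{\rm perf}.$$

We claim that the intersection is $Z$. Let $fu^\alpha$ belong to it. Taking $w=\prod u_\chi$ shows that $f$ is a polynomial. For $g\ne0$, take
$$w_g=\prod_{\chi(g)=0}u_\chi\prod_{\chi(g)\ne0}a_\chi.$$
Multiplication by $w_g$ raises $\deg_g$ and $\delta_g$ by the same amount. So $w_g^Nfu^\alpha\in Z$ implies $\deg_gf\le\delta_g(\alpha)$, which proves the claim. The Borel map is therefore an isomorphism
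$$\Pi(E)\cong Z_{\rm perf}.\tag{6}$$

To prove (Q3), fix $g\neq 0$ and compare two ring homomorphisms on $Z_{\rm perf}$. The first sends $fu^\alpha$ to $\varepsilon^{-1}$ times the coefficient of $t^{\delta_g(\alpha)}$ in $f(x+tg)$. The second is $b\Psi^{\langle g\rangle}$, with values regarded as polynomials on $E$.

If $\chi(g)=0$, both send $(u_\chi,a_\chi)$ to $(1,\chi)$. If $\chi(g)\ne0$, both send it to $(0,1)$; here $\Psi^{\langle g\rangle}u_\chi$ lies in $H_2(S^0)=0$. So the two maps agree on $Z^+_{\rm perf}$ and send $w_g$ to $1$. Since $Z\subseteq Z^+[w_g^{-1}]$, they agree everywhere.

This proves (Q3) for the section $(E,1)$. Applying it to $E=H/K$ and using transitivity of $\Psi$ proves (Q3) for every section of every finite group.

Finally, a family in $\mathcal Q_p(E)$ is determined by $f_{E,1}$, by (Q3) and (Q2). Condition (Q3) also shows that $f_{E,1}u^\alpha\in Z_{\rm perf}$. Thus (6) factors as $\theta$ followed by an injection $\mathcal Q_p(E)\to Z_{\rm perf}$. Both maps are therefore isomorphisms. ∎

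## 7. Proof of Theorem A

### Step 1: $p$-groups

We prove that $\theta$ is an isomorphism by induction on $|G|$, for all lists at once. By Proposition 6.3, we may assume that the Frattini subgroup $\Phi$ of $G$ is nontrivial.

Let $W$ be the sum of the nontrivial characters of $G/\Phi$. Then $W^G=0$. Every proper subgroup $J$ lies in the kernel of one of these characters, so $W^J\ne0$. We may add $W$ to the list, since the theorem for a list implies it for every sublist. Write $I=I_\Phi$ and $A=A_\Phi$ for the spectra in (4).

We claim that $I[a_W^{-1}]=S^{\infty W}\wedge I$ is zero. Its restriction to each proper subgroup $J$ is zero, because $W^J\ne0$. Its $G$-homotopy is the reduced Bredon homology of $S^{\infty W}$ with coefficients in $\underline\pi_0I$. All isotropy groups of $S^{\infty W}$ contain $\Phi$, and $\underline\pi_0I$ vanishes on such groups. So the cellular chain complex is zero, which proves the claim.

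The module $I$ has finite type, since each $\pi_*I\langle\mathbf m\rangle$ with $\mathbf m\in\mathbb N^r$ is the Bredon homology of a finite complex with finite coefficients. Corollary 4.3 gives an $N\ge1$ such that
$$a_W^N\cdot\pi_\star I=0.\tag{7}$$

For $n\ge1$, form the pullback of commutative algebras
$$B_n=A\times_{A^{S(nW)}}\mathbf H^{S(nW)}.$$
Lemma 5.1 and (5) give
$$\Pi^G(B_n)=\Pi(G/\Phi)\times_{\lim_{\Phi\le J<G}\Pi(J/\Phi)}\ \lim_{J<G}\Pi(J).\tag{8}$$
In particular, $\Pi^G(B_{2N})\to\Pi^G(B_N)$ is an isomorphism.

The fibre of $\mathbf H\to B_n$ is the fibre of $I\to I^{S(nW)}$, namely $S^{-nW}\wedge I$. Its map to $\mathbf H$ factors through $a_W^n:S^{-nW}\wedge I\to I$. The transition map from the fibre for $2N$ to the fibre for $N$ is $a_W^N$. By (7) and the long exact sequences:

- the map $\pi_\star\mathbf H\to\pi_\star B_N$ is injective;
- its image contains the image of $\pi_\star B_{2N}\to\pi_\star B_N$.

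Passing to perfections, we conclude that $\Pi(G)$ is the ring (8).

The ring $\mathcal Q_p(G)$ satisfies the same formula. To see this, call a section $(H,K)$ *of the first kind* if $K\supseteq\Phi$, and *of the second kind* if $H\ne G$. Every section is of at least one kind, because $G/K$ elementary abelian forces $K\supseteq\Phi$. Each relation (Q1)–(Q3) involves two sections of the first kind or two of the second kind. So an element of $\mathcal Q_p(G)$ is a compatible family of each kind, with the two agreeing on the overlap. This is (8) with $\mathcal Q_p$ in place of $\Pi$.

All groups on the right of (8) have order less than $|G|$. Hence $\theta$ is an isomorphism for $G$.

### Step 2: arbitrary finite groups

The unit of $\underline{\mathbb F}_p$ is a transfer from a Sylow $p$-subgroup. The stable element formula (Dress induction) therefore gives
$$H_*^G(S^\alpha;\mathbb F_p)=\lim_{J\text{ a }p\text{-subgroup}}H_*^J(S^\alpha;\mathbb F_p),\tag{9}$$
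where the limit is over the orbits $G/J$. This limit is finite, so $\Pi(G)=\lim_J\Pi(J)$. By definition, $\mathcal Q_p(G)=\lim_J\mathcal Q_p(J)$. Step 1 now proves the second isomorphism of Theorem A.

### Step 3: integral coefficients

The map $\mathcal R^{\rm ev}(G;\mathbb Z)/p\to\mathcal R^{\rm ev}(G;\mathbb F_p)$ is injective by the coefficient exact sequence. It remains to lift a $p$-power of each homogeneous class $z$ in the target.

The Bockstein of $0\to\mathbb Z/p\to\mathbb Z/p^{s+1}\to\mathbb Z/p^s\to0$ is a derivation, so it kills $p$-th powers of even classes. Inductively, $z^{p^s}$ lifts to $\mathbb Z/p^{s+1}$ coefficients. Its integral Bockstein is thus $p^s$ times a $p$-power torsion class.

Every integral torsion class restricts to zero on the trivial group, so it is killed by $\operatorname{tr}\circ\operatorname{res}=|G|$. Hence $z^{p^s}$ lifts integrally for large $s$. This completes the proof of Theorem A. ∎

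**Remark 7.1 (real degrees).** For $p=2$, the inclusion of the part in degrees $2RO(G)$ into the whole mod $2$ ring is itself an F-isomorphism. For odd $p$, classes of odd total dimension square to zero mod $p$. Also, every real representation of a $p$-subgroup is the sum of a complex representation and a trivial one. So Step 1 and formula (9), which holds in every real degree, cover the remaining degrees.

**Example 7.2.** Let $G=C_{p^n}$, and put $d_j=\dim\alpha^{C_{p^j}}-i$. The polynomial on the section $(C_{p^j},C_{p^{j-1}})$ is a scalar multiple of $x^{d_{j-1}}$. By (Q3), it can be nonzero only if $d_{j-1}\ge0\ge d_j$.

For $C_4$, let $\sigma$ be the real sign representation and take $i=0$. The degrees $\lambda-2\sigma$ and $2\sigma-\lambda$ give $(d_0,d_1,d_2)=(0,-1,0)$ and $(0,1,0)$. Each carries exactly one nonzero family. These correspond to the classes $u_\lambda/u_{2\sigma}$ and $(2u_{2\sigma})/u_\lambda$ of [Ge].

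## 8. Consequences

### Proof of Theorem C

A form $f$ of degree $d$ has multiplicity $d-\deg_gf$ at the point $C=\langle g\rangle$. The first claim therefore follows from (6) and Proposition 6.3.

Now let $E=(C_p)^3$ with $p\ge5$. Take the list to contain one character from each conjugate pair of nontrivial characters. Then $\mathcal R(E;\mathbb Z)$ is the whole $RO(E)$-graded ring, and its odd classes square to zero.

Let $\widetilde X$ be the blow-up of $\mathbb P^2_{\overline{\mathbb F}_p}$ at all its $\mathbb F_p$-points. Write $h$ for the class of a line and $e_C$ for the exceptional classes. Consider the linear map
$$(\mathbf m,i)\longmapsto(\dim\alpha-i)\,h-\sum_C(\dim\alpha^C-i)\,e_C\ \in\operatorname{Pic}\widetilde X.$$
It is rationally surjective. Indeed, by character theory, the fixed-point dimensions for the cyclic subgroups of $E$ are linearly independent functionals on the representation ring.

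By Theorem A and the first claim, a degree has a positive multiple containing a non-nilpotent class of $\mathcal R^{\rm ev}(E;\mathbb Z)/p$ exactly when its divisor class has an effective positive multiple. Suppose that $\mathcal R(E;\mathbb Z)$ is finitely generated modulo nilpotents. Then the effective cone of $\widetilde X$ is finitely generated. By pushforward, so is the effective cone of the blow-up $X$ of $\mathbb P^2$ at the nine affine points $\{0,\pm1\}^2$. We rule this out using a pencil of cubics, following the approach of Totaro [T] to Nagata's counterexamples.

The nine points are the transverse intersection of the cubics $x(x^2-z^2)=0$ and $y(y^2-z^2)=0$. Their pencil gives a morphism $X\to\mathbb P^1$ with fibre class $F=3h-\sum e_j$, and $F^2=0$.

An irreducible curve orthogonal to $F$ is a component of a fibre. Its class is therefore $F$, the class of a line through three of the nine points, or $F$ minus the class of such a line. As $p\ge5$, there are exactly eight such lines: three horizontal, three vertical and two diagonal. The horizontal classes sum to $F$, and so do the vertical classes. Thus the curves orthogonal to $F$ span a subspace of dimension at most $7$, containing $F$, in the $10$-dimensional space $\operatorname{Pic}(X)\otimes\mathbb Q$.

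Choose $D$ orthogonal to this subspace and not proportional to $F$. The Hodge index theorem gives $D^2<0$. By assumption, finitely many irreducible curves generate the effective cone. For small rational $\eta>0$, the class $F+\eta D$ is nonnegative on each of them, so it is nef. But $(F+\eta D)^2=\eta^2D^2<0$, which is impossible for a nef class. ∎

### Rationality and growth

**Corollary 8.1.** *Let $G$ be a compact Lie group, $V$ a complex representation of dimension $n$, and $k$ a field. Both series*
$$\sum_{m\ge0,\,i}\dim_kH_i^G(S^{mV};k)\,t^iq^m\qquad\text{and}\qquad\sum_{m\ge0,\,i}\dim_k\widetilde H_i(S^{mV}/G;k)\,t^iq^m$$
*are rational functions with denominator $\prod_{l=0}^n(1-t^{2l}q)$.*

*Proof.* The first claim follows from Theorem B(b) and the Hilbert–Serre theorem. For the second, Brown representability gives an $\mathbf H$-module $M$ representing $N\mapsto\operatorname{Hom}_k(\pi_0^GN,k)$. For $m\geq 0$ we have $\pi_iM\langle m\rangle=\widetilde H_i(S^{mV}/G;k)$. So $M$ has finite type, and Theorem 4.1 applies. ∎

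**Corollary 8.2.** *Let $G$ be finite. The total dimension of $H_*^G(S^{mV};\mathbb F_p)$ is a polynomial in $m$ for large $m$. Its degree is the maximum, over all sections $(H,K)$, of the rank of the image of $H/K$ in $GL(V^K)$.*

*Proof.* Use the list consisting of $V$ alone. By Theorem B(b), the dimension is eventually a polynomial, of degree one less than the Krull dimension of the even part of $\mathcal R^+(G)$.

On even parts, the map $\mathcal R^+(G)\to\prod_{(H,K)}\mathcal R^+(H/K)$ has nilpotent kernel by Theorem A. It is finite by Theorem 4.1, applied to the modules $A_K$. So the Krull dimension is the largest dimension of a factor.

By Section 6, the even part of the factor for $(H,K)$ is F-isomorphic to the domain $\bigoplus_{m\geq 0}Z_{mV^K}u^m$. By Lemma 6.2, its fraction field is generated by $u$ and the linear forms occurring in $V^K$. Its dimension is therefore one more than the rank of the image of $H/K$ in $GL(V^K)$. ∎
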